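\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\vN}{\operatorname{vN}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ls}{\operatorname{ls}}
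\newcommand{\rs}{\operatorname{rs}}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Sharp bounds on algebraic relations and on zero divisors]{Sharp bounds on algebraic relations and on zero divisors for arbitrary non-microstates free entropy dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the non-microstates free entropy dimension of a self-adjoint tuple $X=(X_1,\dots,X_n)$ controls the ranks of all matrices of polynomials in $X$, whether or not it is maximal. If $A$ has entries of degree at most $d$, then the von Neumann rank of $A(X)$ is at least $1-\sqrt{d(n-\delta^\ast(X))}$ times the inner rank of $A$. In particular, an algebraic relation of degree $d$ forces $\delta^\ast(X)\leq n-1/d$. Moreover, $1-\delta^\ast(P(X))\leq d(n-\delta^\ast(X))$ for every self-adjoint polynomial $P$ of degree $d\geq1$. These bounds are optimal for all $n$ and $d$, throughout the range in which they are non-trivial.

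The rank bound holds in fact for arbitrary, not necessarily self-adjoint, tuples, with $\delta^\ast$ replaced by the larger quantity $\Delta_1$ that is defined by trace class cycles. The case of maximal dimension gives back the theorem of Mai, Speicher, and Weber on the absence of zero divisors.
\end{abstract}

\maketitle

\section{Introduction}

Voiculescu's free entropy dimension \cite{Voi94,Voi98} measures how many degrees of freedom a tuple of non-commutative random variables has. For one self-adjoint variable its meaning is completely understood, since
\begin{equation}\label{eq:one-variable}
1-\delta^\ast(X_1)=\sum_{t\in\R}\mu_{X_1}(\{t\})^2,
\end{equation}
where $\mu_{X_1}$ is the distribution of $X_1$. Thus the dimension is maximal precisely when there are no atoms. The formula says more, though: it tells us how much dimension an atom of a given size costs.

For several variables $X=(X_1,\dots,X_n)$, the role of atoms is played by the kernels of the operators $P(X)$, where $P$ is a non-commutative polynomial, and the qualitative half of this picture is well established. Shlyakhtenko and Skoufranis \cite{SS15} excluded such kernels for free variables without atoms. Mai, Speicher, and Weber \cite{MSW17} and Charlesworth and Shlyakhtenko \cite{CS16} showed that the condition $\delta^\ast(X)=n$ on the non-microstates free entropy dimension suffices. Mai, Speicher, and Yin \cite{MSY18,MSY23} extended this to matrices of polynomials and to rational functions, and proved that $X$ generates the free field if and only if the quantity $\Delta(X)$ of Connes and Shlyakhtenko \cite{CS05} equals $n$. Recently, Augat, Martin, Shamovich, and Tornes \cite{AMST26} treated matrices of analytic functions under the condition $\Delta_1(X)=n$, where $\Delta_1$ is a trace class variant of $\Delta$ with $\delta^\ast\leq\Delta_1\leq\Delta$. Under the stronger condition of finite free Fisher information, Banna and Mai \cite{BM20} obtained H\"older estimates for the distribution of $P(X)$.

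All of these results concern tuples of maximal dimension. Formula \eqref{eq:one-variable} suggests that this is only the endpoint of an inequality, and leads to the following questions.
\begin{itemize}
\item By how much must an algebraic relation of degree $d$ lower the dimension?
\item How large can the kernel of $P(X)$, or of a matrix of polynomials in $X$, be for a given value of the dimension?
\end{itemize}
There are upper bounds for related dimensions in terms of the Jacobian of a relation at $X$, due to Jung \cite{Jun16} and to Charlesworth and Nelson \cite{CN22}, but one has to know the rank of that Jacobian to apply them. Atoms of polynomials in \emph{free} variables with given atoms were described in \cite{ACSY24}. A finite-dimensional relative of the first question, concerning the fibers of matrix word maps, was studied by Glazer and Hendel \cite{GH19}.

We give sharp answers to both questions. With every tuple $X$ we associate numbers $m_1\geq m_2\geq\dots\geq0$ such that
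$$\sum_{j\geq1} m_j^2\leq n-\Delta_1(X)\qquad\text{and}\qquad \rk A(X)\geq(1-m_1-\dots-m_d)\,\rho(A)$$
for all $d$ and all matrices $A$ of degree at most $d$. Here $\rk$ is the von Neumann rank and $\rho$ the inner rank. For one self-adjoint variable, the masses of the atoms are such numbers. So the worst case is always the case of one variable, regardless of $n$, of the size of $A$, and of any dependence between the $X_i$. For self-adjoint $X$ and a self-adjoint polynomial $P$ of degree $d\geq1$ it follows that
$$\sum_{t\in\R}\mu_{P(X)}(\{t\})^2\leq d\,\big(n-\delta^\ast(X)\big).$$

Our proof starts from two known ideas. One is to lower the degree by a non-commutative derivative, as in \cite{MSW17,CS16}. The other is that a kernel and a cokernel together produce cycles, as in \cite{CS16,MSY23}. To count these cycles without loss, we use an element of maximal rank in the partial transpose of the kernel. This is a von Neumann algebra version of a classical device from linear algebra \cite{Fla62,Ami65}. In Section \ref{sec:linear} we develop it and settle the case of linear matrices, where even $\Delta$ can be used. Section \ref{sec:main} treats arbitrary degrees. There the derivative has its coefficients in a $\mathrm{II}_1$ factor, so we allow such coefficients from the start. We also allow rows of different degrees, and the numbers $m_j$ arise from a fixed point argument as the proportions in which these degrees occur in an extremal example.

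\section{Cycles and kernels of linear matrices}\label{sec:linear}

We write $\cP=\C\langle Z_1,\dots,Z_n\rangle$. The degree of a matrix $A$ over $\cP$ is the largest degree of an entry, and $A$ is \emph{linear} if its degree is at most one. The \emph{inner rank} $\rho(A)$ is the least $r$ such that $A$ is the product of a matrix with $r$ columns and a matrix with $r$ rows. A square matrix is \emph{full} if its inner rank equals its size. We use three standard facts. First, $\rho(A)$ is the rank of $A$ over the free skew field \cite[Theorem 7.5.13]{Coh06}; in particular, it is additive on direct sums. Second, $A$ has a full square submatrix of size $\rho(A)$ \cite[Theorem 5.4.9]{Coh06}. Third (see, for instance, \cite[Lemma 3.1]{SV25}),
\begin{equation}\label{eq:inner-rank}
\rho(A)=\max\big\{\tfrac1k\operatorname{rank}A(y)\ \big|\ k\geq1,\ y\in M_k(\C)^n\big\}.
\end{equation}

By a \emph{finite algebra} we mean a von Neumann algebra $N$ with a faithful normal finite trace, which need not be normalized. All traces are denoted by $\tau$. Tensor products carry the product trace, and matrices over $N$ carry $\operatorname{Tr}\otimes\tau$ unless stated otherwise. We often omit tensor factors that are equal to $1$. Every non-zero finite algebra embeds into a $\mathrm{II}_1$ factor, preserving the unit and the trace; one may take a free product with a free group factor.

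Let $L^0(N)\supseteq L^2(N)$ be the $\ast$-algebra of affiliated operators. For $a\in L^0(N)$, we denote by $\ls(a)$ and $\rs(a)$ the left and right support projections, and we put $\rk(a):=\tau(\ls(a))=\tau(\rs(a))$. The rank is subadditive and does not increase under multiplication, and $a$ is invertible in $L^0(N)$ if $\rk(a)=\tau(1)$. For a projection $e$ with complement $e^\perp=1-e$ we have
\begin{equation}\label{eq:rank}
\rk(ae)=\tau(e)-\tau\big(e\wedge\rs(a)^\perp\big)=\rk(a)-\tau\big(\rs(a)\wedge e^\perp\big).
\end{equation}

From now on, $(M,\tau)$ is a tracial $W^\ast$-probability space, so that $\tau(1)=1$, and $X=(X_1,\dots,X_n)$ is a tuple of not necessarily self-adjoint elements of $M$. We put $M_0:=\vN(X_1,\dots,X_n)$. Enlarging $M$, we may and do assume that it is a $\mathrm{II}_1$ factor. We identify $L^2(M_0\vt M_0^\op)$ with the Hilbert--Schmidt operators on $L^2(M_0)$, by letting $a\otimes b^\op$ act as $x\mapsto\tau(bx)a$.

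\begin{definition}
A row $T=(T_1,\dots,T_n)\in L^2(M_0\vt M_0^\op)^n$ is a \emph{cycle} if
$$\sum_{i=1}^nT_i\,(X_i\otimes1-1\otimes X_i^\op)=0,$$
the product being that of $M_0\vt M_0^\op$. The closures of the spaces of finite rank cycles and of trace class cycles are left modules over $M_0\vt M_0^\op$. Hence they have the form $L^2(M_0\vt M_0^\op)^nE$ and $L^2(M_0\vt M_0^\op)^nE_1$ with projections $E\leq E_1$ in $M_n(M_0\vt M_0^\op)$. We put
$$\Delta(X):=n-\tau(E),\qquad \Delta_1(X):=n-\tau(E_1).$$
\end{definition}

The quantity $\Delta$ was introduced in \cite{CS05}, and $\Delta_1$ is due to Charlesworth and Shlyakhtenko; see \cite[Section 1]{AMST26}. The cycle condition is often written as $\sum_i[T_i,X_i]=0$. This gives the same dimensions, as one sees by applying the anti-automorphism $a\otimes b^\op\mapsto b\otimes a^\op$.

Our aim in this section is Theorem \ref{thm:linear}. It rests on two propositions, which we formulate for arbitrary degrees and coefficients, since Section \ref{sec:main} needs them in this generality.

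Let $N$ be a finite algebra and let $A=\sum_wA_w\,w\in N\otimes\cP$, where $w$ runs over the monomials. We put
$$A(X):=\sum_ww(X)\otimes A_w,\qquad p:=\rs(A(X))^\perp,\qquad q:=\ls(A(X))^\perp.$$
The projections $p$ and $q$ lie in $M_0\vt N$ and have the same trace. The \emph{partial transposition} $u\mapsto u^\Gamma$ is the unitary from $L^2(M\vt N)$ to $L^2(M^\op\vt N)$ given by $a\otimes y\mapsto a^\op\otimes y$. It satisfies
\begin{equation}\label{eq:Gamma}
\big((a\otimes y)\,u\,(b\otimes y')\big)^\Gamma=(b^\op\otimes y)\,u^\Gamma\,(a^\op\otimes y').
\end{equation}
Hence the transposed kernel
$$\cK:=\{u^\Gamma\mid u\in pL^2(M\vt N)\}$$
is a closed subspace which is invariant under left multiplication by $M^\op$ and under right multiplication by $N$. For $z\in\cK$, we define a row $A^z=(A^z_1,\dots,A^z_n)$ of polynomials with coefficients in $L^2(M^\op\vt N)$ by
\begin{equation}\label{eq:derivative}
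A^z_i:=\sum_w\ \sum_{w=w'Z_iw''}\big[(1\otimes A_w)\,z\,(w''(X)^\op\otimes1)\big]\,w'.
\end{equation}
This is the non-commutative derivative $\partial_iA$, with its second leg evaluated at $X$ and applied to a kernel vector. The entries of $A^z(X)$ lie in $L^2(M\vt M^\op\vt N)$, and we let $q$ act on the first and third legs.

\begin{proposition}\label{prop:cycles}
For every $z\in\cK$, the following statements hold.
\begin{itemize}
\item[(a)] $\sum_{i=1}^nA^z_i\,(Z_i-X_i^\op)=Az$, where $Az:=\sum_w[(1\otimes A_w)z]\,w$.
\item[(b)] If $z=z(1\otimes f)$ for a projection $f\in N$, then
$$\rk\big(qA^z(X)\big)\leq\big(n-\Delta_1(X)\big)\,\tau(f).$$
If $N$ is finite-dimensional, then $\Delta_1$ can be replaced by $\Delta$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Write $z=u^\Gamma$. Since $w''(X)^\op X_i^\op=(X_iw''(X))^\op$, the contribution of each $w$ to the left hand side telescopes. What remains is $Az$ minus
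$$\sum_w(1\otimes A_w)\,z\,(w(X)^\op\otimes1)=(A(X)u)^\Gamma=0.$$

(b) Put $T:=qA^z(X)$ and consider first $z=p^\Gamma$. By (a) and $qA(X)=0$, the slice $(\id\otimes\id\otimes\tau)(Ty)$ is a cycle for every $y\in N$. Each $T_iy$ is a finite sum of products of an element $v\in M_0\vt N$ in the first and third legs with an element $z'\in L^2(M_0^\op\vt N)$ in the second and third legs. Expand $v=\sum_kv_k\otimes\omega_k$ and $z'=\sum_kz_k\otimes\omega_k^\ast$ in an orthonormal basis $(\omega_k)$ of $L^2(N)$. The slice of their product is $\sum_kv_k\otimes z_k$, and $\sum_k\|v_k\|_2\|z_k\|_2\leq\|v\|_2\|z'\|_2$. So all slices of $T$ are trace class cycles, which implies
\begin{equation}\label{eq:TE}
T=T(E_1\otimes1).
\end{equation}
If we replace $p^\Gamma$ by $(b^\op\otimes1)p^\Gamma(1\otimes y)$ with $b\in M$ and $y\in N$, then $T$ is multiplied by $b^\op$ from the left and by $y$ from the right, and \eqref{eq:TE} persists. These elements span a dense subspace of $\cK$, and $T$ depends $L^2$-continuously on $z$. Hence \eqref{eq:TE} holds for all $z\in\cK$. If $z=z(1\otimes f)$, we get $T=T(E_1\otimes f)$, and so $\rk(T)\leq\tau(E_1)\tau(f)$. For finite-dimensional $N$ the slices above have finite rank, and $E$ can be used instead of $E_1$.
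\end{proof}

To profit from this upper bound, we need elements $z$ of large rank. The following lemma adapts familiar facts about spaces of matrices.

\begin{lemma}\label{lem:max-rank}
Let $N$ be a finite algebra and $\cS\subseteq L^2(N)$ a linear subspace.
\begin{itemize}
\item[(a)] If $\cS$ is closed and $f_1,\dots,f_D\in N$ are projections, then there is $z\in\cS$ such that $f_jz$ has maximal rank in $f_j\cS$ for every $j$.
\item[(b)] If $z$ has maximal rank in $\cS$, then $\ls(z)^\perp\,\cS\,\rs(z)^\perp=\{0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
The rank is lower semicontinuous on $L^2(N)$. Indeed, suppose that $z_k\to z$ and $\rk(z_k)\leq\theta$. A weak$^\ast$ cluster point $y$ of the projections $\rs(z_k)^\perp$ satisfies $0\leq y\leq1$, $zy=0$, and $\tau(y)\geq\tau(1)-\theta$. Thus $\rk(z)\leq\theta$.

(a) For any $z_0,z_1\in L^2(N)$ we have $\rk(z_0+tz_1)\geq\rk(z_1)$ for all but countably many $t\in\C$. To see this, put $r:=\rs(z_1)$ and choose $y\in rL^0(N)$ with $yz_1=r$. Then $y(z_0+tz_1)r=a+tr$ with $a\in L^0(rNr)$. Eigenspaces of $a$ for distinct eigenvalues are linearly independent, so their dimensions add up to at most $\tau(r)$, and only countably many are non-zero.

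It follows that, for each $j$ and $k$, the set of $z\in\cS$ with $\rk(f_jz)>\sup\rk(f_j\cS)-1/k$ is open and dense in $\cS$. Baire's theorem gives a point in all of these sets.

(b) Let $x\in\cS$ and $r:=\rs(z)$. For $t\neq0$, the element
$$(z+tx)(r+t^{-1}r^\perp)=z+txr+xr^\perp$$
has rank at most $\rk(z)$. Letting $t\to0$, we find that $z':=z+xr^\perp$ has rank at most $\rk(z)$. But $z=z'r$ gives $\ls(z)\leq\ls(z')$. Hence these two projections agree, and $\ls(z)^\perp xr^\perp=\ls(z)^\perp z'=0$.
\end{proof}

The second proposition says that $\cK$ can only fail to contain elements of large rank if $p$ is annihilated by a large product projection.

\begin{proposition}\label{prop:rectangle}
Assume that $N$ is a factor. Let $e\in M^\op$ and $f,f'\in N$ be projections with $f\neq0$, let $z$ have maximal rank in $(e\otimes f')\cK(1\otimes f)$, and put $c:=e\otimes f'-\ls(z)$. Then there is a projection $g\in N$ with $c\leq e\otimes g$ such that
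$$\rk(g'p)\leq\frac{\rk(z)}{\tau(f)}\,\tau(g')\qquad\text{for all projections $g'\leq g$ in $N$.}$$
\end{proposition}

\begin{proof}
Put $c':=1\otimes f-\rs(z)$. Lemma \ref{lem:max-rank}(b) gives $c\,\cK\,c'=\{0\}$. By the invariance of $\cK$, this remains true if we conjugate $c$ by a unitary of $M^\op$ and $c'$ by a unitary of $N$. The supremum of these conjugates of $c$ commutes with the factor $M^\op$, so it has the form $1\otimes g$. Likewise, the supremum of the conjugates of $c'$ has the form $h^\op\otimes1$. Thus $(1\otimes g)\cK(h^\op\otimes1)=\{0\}$, which by \eqref{eq:Gamma} means that $(h\otimes g)p=0$.

Clearly $c\leq e\otimes g$. From $c'\leq h^\op\otimes f$ we obtain $\tau(f)-\rk(z)\leq\tau(h)\tau(f)$, that is, $\tau(h^\perp)\leq\rk(z)/\tau(f)$. For $g'\leq g$ we have $g'p=(h^\perp\otimes g')p$, and the claim follows.
\end{proof}

Together, the two propositions yield a quantitative form of the theorem of Mai, Speicher, and Yin \cite[Theorem 1.1]{MSY23} that full linear matrices have no kernel when $\Delta(X)=n$.

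\begin{theorem}\label{thm:linear}
Every linear matrix $A$ over $\cP$ satisfies
$$\rk A(X)\geq\Big(1-\sqrt{n-\Delta(X)}\Big)\,\rho(A).$$
\end{theorem}

\begin{proof}
Put $\theta:=\sqrt{n-\Delta(X)}$, and suppose that $A$ is a counterexample with $k:=\rho(A)$ minimal. Passing to a submatrix, we may assume that $A$ is a full $k\times k$ matrix. We regard it as an element of $N\otimes\cP$, where $N=M_k(\C)$ carries the normalized trace. Then $\kappa:=\tau(p)>\theta$.

If $g\in N$ is a non-zero projection, then $Ag^\perp$ has inner rank $k\tau(g^\perp)<k$. By minimality and \eqref{eq:rank}, we get $\tau(p\wedge g^\perp)\leq\theta\tau(g^\perp)$, and hence
$$\rk(gp)=\kappa-\tau(p\wedge g^\perp)\geq\kappa\,\tau(g).$$
Choose a projection $e\in M^\op$ of trace $\kappa$ and an element $z$ of maximal rank in $(e\otimes1)\cK$. If $\rk(z)<\kappa$, then Proposition \ref{prop:rectangle} with $f=f'=1$ gives $g\neq0$ with $\rk(gp)<\kappa\tau(g)$, which is impossible. Thus $\rk(z)=\kappa$.

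Since $A$ is linear, the row $A^z$ is constant, and its left support is at most $e\otimes1$. By \eqref{eq:inner-rank}, there is a tuple $y$ of matrices such that $A(y)$ is invertible. Evaluating Proposition \ref{prop:cycles}(a) at $y$ shows that $\rk(A^z)\geq\rk(z)=\kappa$. So the left support of $A^z$ equals $e\otimes1$. As $q$ and $e$ act on different legs, it follows that $\rk(qA^z)=\tau(q)\tau(e)=\kappa^2$. Now Proposition \ref{prop:cycles}(b) gives $\kappa^2\leq\theta^2$, a contradiction.
\end{proof}

We close this section with the consequence for rational functions.

\begin{corollary}
Let $R=uL^{-1}v$ be a non-zero element of the free field, where $L$ is a full linear $k\times k$ matrix, $u$ is a scalar row, and $v$ is a scalar column. If $L(X)$ is invertible over $L^0(M)$, then $R(X)=uL(X)^{-1}v$ satisfies
$$1-\rk R(X)\leq(k-1)\sqrt{n-\Delta(X)}.$$
\end{corollary}

\begin{proof}
After scalar changes of bases, $u$ and $v$ are the last basis vectors. Let $L'$ be the upper left block of $L$ of size $k-1$. Both over the free field and after evaluation at $X$, elementary operations transform $\left(\begin{smallmatrix}L&v\\u&0\end{smallmatrix}\right)$ into $\diag(L,-R)$ and also into $\diag(L',1,1)$. Hence $\rho(L')=k-1$ and $1-\rk R(X)=k-1-\rk L'(X)$. Apply Theorem \ref{thm:linear} to $L'$.
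\end{proof}

\section{Non-microstates free entropy dimension and the size of zero divisors}\label{sec:main}

A polynomial of high degree could be handled by linearizing it, but the resulting bound would depend on the size of the linearization, which can be exponential in the degree. Our main result involves the degree alone. The definitions of $\delta^\ast$ and of its variant $\hat\delta^\star$ are recalled in Subsection \ref{subsec:definitions}.

\begin{theorem}\label{thm:main}
Let $X=(X_1,\dots,X_n)$ be any tuple in a tracial $W^\ast$-probability space. There are numbers $m_1\geq m_2\geq\dots\geq0$ with
$$\sum_{j=1}^\infty m_j^2\leq n-\Delta_1(X)$$
such that, for every $d$, every matrix $A$ over $\cP$ of degree at most $d$ satisfies
\begin{equation}\label{eq:main}
\rk A(X)\geq(1-m_1-\dots-m_d)\,\rho(A).
\end{equation}
In particular,
\begin{equation}\label{eq:main-sqrt}
\rk A(X)\geq\Big(1-\sqrt{d\,(n-\Delta_1(X))}\Big)\,\rho(A).
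\end{equation}
If the $X_i$ are self-adjoint, the same holds with $\hat\delta^\star$ or $\delta^\ast$ in place of $\Delta_1$.
\end{theorem}

Since one sequence serves all degrees, we can bound all eigenspaces at once.

\begin{corollary}\label{cor:atoms}
Let $A$ be a $k\times k$ matrix over $\cP$ of degree at most $d$, where $d\geq1$, and put $\kappa_\lambda:=\frac1k\big(\rho(A-\lambda)-\rk(A(X)-\lambda)\big)$ for $\lambda\in\C$. Then
$$\sum_{\lambda\in\C}\kappa_\lambda^2\leq d\,\big(n-\Delta_1(X)\big).$$
In particular, if $X$ is self-adjoint and $P\in\cP$ is self-adjoint of degree $d\geq1$, then
$$1-\delta^\ast(P(X))=\sum_{t\in\R}\mu_{P(X)}(\{t\})^2\leq d\,\big(n-\delta^\ast(X)\big).$$
\end{corollary}

\begin{proof}
We have $\kappa_\lambda\geq0$, since a factorization of $A-\lambda$ can be evaluated at $X$. Let $\lambda_1,\dots,\lambda_l$ be distinct and ordered so that $a_i:=\kappa_{\lambda_i}$ is non-increasing. For $j\leq l$, the matrix $\diag(t-\lambda_1,\dots,t-\lambda_j)$ is equivalent over $\C[t]$ to $\diag(1,\dots,1,\prod_{i\leq j}(t-\lambda_i))$. Substituting $A$ for $t$, we see that $B:=\prod_{i\leq j}(A-\lambda_i)$ satisfies
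$$k(a_1+\dots+a_j)=\rho(B)-\rk B(X)\leq k(m_1+\dots+m_{jd}).$$
With $\bar m_i:=m_{(i-1)d+1}+\dots+m_{id}$, summation by parts gives $\sum_ia_i^2\leq\sum_ia_i\bar m_i$. By the Cauchy--Schwarz inequality, $\sum_ia_i^2\leq\sum_i\bar m_i^2\leq d\sum_jm_j^2$. For the last statement, use $\rho(P-t)=1$, formula \eqref{eq:one-variable}, and $\delta^\ast\leq\Delta_1$.
\end{proof}

The proof of Theorem \ref{thm:main} is organized as follows. In Subsection \ref{subsec:reference} we construct a reference point $Y$, which provides a substitute for the inner rank when the coefficients are operators. In Subsection \ref{subsec:extremal} we define the numbers $m_j$, in such a way that a version of \eqref{eq:main} holds by construction and is nearly an equality for a suitable polynomial. Differentiating that polynomial gives the bound on $\sum_jm_j^2$ in Subsection \ref{subsec:reduction}. Subsection \ref{subsec:proof} completes the proof and shows that the result is optimal.

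\subsection{Non-microstates free entropy dimension}\label{subsec:definitions}

Let $X$ be self-adjoint, let $S_1,\dots,S_n$ be free standard semicircular elements which are free from $X$, and put $X^t:=X+\sqrt t\,S$. With Voiculescu's free Fisher information $\Phi^\ast$ and free entropy $\chi^\ast$ from \cite{Voi98}, one defines
$$\delta^\ast(X):=n-\liminf_{t\searrow0}\frac{\chi^\ast(X^t)}{\log\sqrt t},\qquad\hat\delta^\star(X):=n-\liminf_{t\searrow0}t\,\Phi^\ast(X^t).$$
For $n=1$, formula \eqref{eq:one-variable} follows from \cite[Section 6]{Voi94} and \cite[Proposition 7.6]{Voi98}. In general,
\begin{equation}\label{eq:chain}
\delta^\ast(X)\leq\hat\delta^\star(X)\leq\Delta_1(X)\leq\Delta(X).
\end{equation}
The first inequality is \cite[Lemma 4.1]{CS05}, the last is obvious, and the second is proved in the appendix. Hence it suffices to prove Theorem \ref{thm:main} for $\Delta_1$.

\subsection{A reference point}\label{subsec:reference}

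Fix $k\geq1$ and let $U_0,V_0\in M_k(\C)$ be the clock and shift matrices. They commute up to a primitive $k$-th root of unity, and the products $U_0^aV_0^b$ with $0\leq a,b<k$ form a basis of $M_k(\C)$. In $L^\infty(\T^2)\otimes M_k(\C)$, with its normalized trace, consider the unitaries
$$W_\gamma(\zeta_1,\zeta_2):=\zeta_1^a\zeta_2^b\,U_0^aV_0^b,\qquad\gamma=(a,b)\in\Z^2.$$
Let $\Lambda$ be their linear span and $Q$ its weak closure. The $W_\gamma$ form an orthonormal basis of $L^2(Q)$, and $W_\gamma W_{\gamma'}\in\T\,W_{\gamma+\gamma'}$.

Let $N$ be a finite algebra. We order $\Z^2$ lexicographically. For a non-zero element $c=\sum_\gamma W_\gamma\otimes c_\gamma$ of the algebraic tensor product $\Lambda\otimes N$, the \emph{leading coefficient} $\lc(c)$ is the non-zero $c_\gamma$ with largest $\gamma$; we put $\lc(0):=0$. Ranks of elements of $\Lambda\otimes N$ are taken in $Q\vt N$. For $B\in\Lambda\otimes N$, we call a projection $e\in N$ \emph{$B$-independent} if $\rk(eB)=\tau(e)$. The next lemma is the F\o lner argument of Elek \cite{Ele03}, with operator coefficients.

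\begin{lemma}\label{lem:Folner}
A projection $e\in N$ is $B$-independent if and only if no non-zero $c\in\Lambda\otimes Ne$ satisfies $cB=0$. Moreover, $\rk(B)\geq\rk(\lc(B))$.
\end{lemma}

\begin{proof}
If $e$ is $B$-independent, then $\ls(eB)=e$, so there is no such $c$. Suppose instead that $r:=\rs(eB)$ has trace less than $\tau(e)$. Let $H_R$ be the sum of the spaces $W_\gamma\otimes L^2(N)$ with $\|\gamma\|_\infty\leq R$. For some $R_0$ and all $R$, right multiplication by $B$ is a map of left $N$-modules
$$H_Re\longrightarrow H_{R+R_0}\cap L^2(Q\vt N)r.$$
We normalize dimensions by $\dim L^2(N)=\tau(1)$. The domain has dimension $(2R+1)^2\tau(e)$, whereas the target has dimension at most
$$\sum_{\|\gamma\|_\infty\leq R+R_0}\|(W_\gamma\otimes1)r\|_2^2=(2R+2R_0+1)^2\tau(r).$$
So the kernel is non-zero for large $R$. It is the range of right multiplication by a projection in a matrix algebra over $N$, and a non-zero row of that projection is the required $c$.

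For the last claim, put $e:=\ls(\lc(B))$. A non-zero $c\in\Lambda\otimes Ne$ satisfies $\lc(c)\lc(B)\neq0$, and hence $cB\neq0$. Thus $\rk(B)\geq\rk(eB)=\tau(e)$.
\end{proof}

For a left ideal $J$ of $\Lambda\otimes N$, the set $\lc(J)$ is a left ideal of $N$, since leading exponents can be aligned by multiplying with the $W_\gamma$. The right supports of the elements of a left ideal are upward directed. Therefore the projection $\ini(J):=\sup_{c\in J}\rs(\lc(c))$ satisfies
\begin{equation}\label{eq:initial}
\tau(\ini(J))=\sup_{c\in J}\rk(\lc(c)).
\end{equation}
We abbreviate $\ini(B):=\ini((\Lambda\otimes N)B)$. The purpose of $\Lambda$ is that ranks can be realized by \emph{constant} projections, in the following sense.

\begin{lemma}\label{lem:minors}
Let $B\in\Lambda\otimes N$.
\begin{itemize}
\item[(a)] If $e\leq\bar e$ are projections in $N$ and $e$ is $B$-independent, then there is a $B$-independent projection $e'$ with $e\leq e'\leq\bar e$ and $\tau(e')=\rk(\bar eB)$.
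\item[(b)] We have $\tau(\ini(B))=\rk(B)$, and $\rk(Bg^\perp)=\rk(B)$ for every projection $g\in N$ with $g\wedge\ini(B)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Consider the left ideal $J:=\{c(\bar e-e)\mid c\in\Lambda\otimes N\bar e,\ cB=0\}$ and put $e':=\bar e-\ini(J)$. Then $e\leq e'\leq\bar e$. Suppose that $c\in\Lambda\otimes Ne'$ and $cB=0$. The leading coefficient of $c(\bar e-e)\in J$ has its right support both under $\ini(J)$ and under $e'$, so it vanishes. Thus $c=ce$, and so $c=0$. By Lemma \ref{lem:Folner}, $e'$ is $B$-independent, and in particular $\tau(e')\leq\rk(\bar eB)$.

Conversely, every $c$ as in the definition of $J$ satisfies
$$\rk\big(\lc(c(\bar e-e))\big)\leq\rk(c)\leq\tau(\bar e)-\rk(\bar eB).$$
By \eqref{eq:initial}, this gives $\tau(e')\geq\rk(\bar eB)$.

(b) Put $f:=\ini(B)$, let $g\wedge f=0$, and let $c\in\Lambda\otimes N$. By \eqref{eq:rank}, $\lc(cB)g^\perp$ has the same rank as $\lc(cB)$. In particular, it is the leading coefficient of $cBg^\perp$. So $\rk(Bg^\perp)\geq\rk(\lc(cB))$ by Lemma \ref{lem:Folner}, and $\rk(Bg^\perp)\geq\tau(f)$ by \eqref{eq:initial}.

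It remains to show that $\rk(B)\leq\tau(f)$. By (a), there is a $B$-independent $e$ of trace $\rk(B)$. If $c\in\Lambda\otimes Ne$ and $cBf=0$, then $\lc(cB)=\lc(cB)f=0$, so $cB=0$ and $c=0$. Thus $e$ is also $Bf$-independent, and $\tau(e)=\rk(eBf)\leq\tau(f)$.
\end{proof}

\subsection{Extremal systems}\label{subsec:extremal}

In this subsection and the next, we fix an integer $D\geq1$ and a tuple $Y\in\Lambda^n$. For $A\in N\otimes\cP$, we then have $A(Y)\in\Lambda\otimes N$.

\begin{definition}
A \emph{system} consists of a finite algebra $N$, a polynomial $A\in N\otimes\cP$, and projections $e_0\leq e_1\leq\dots\leq e_D=1$ in $N$ such that $e_jA$ has degree at most $j$ for each $j$. Its \emph{ranks} $r_j$, its \emph{type} $b=(b_1,\dots,b_D)$, and its \emph{defect} are
$$r_j:=\rk(e_jA(Y)),\qquad b_j:=r_j-r_{j-1},\qquad\df(A):=\rk A(Y)-\rk A(X).$$
The system is \emph{regular} if $e_0=0$ and $r_D=\tau(1)$. We allow $N=\{0\}$.
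\end{definition}

For a regular system, $r_j=\tau(e_j)$, and the defect is the trace of the kernel projection $p$ of $A(X)$. Embedding $N$ into a $\mathrm{II}_1$ factor changes none of these quantities.

\begin{lemma}\label{lem:regular}
For every system, there is a regular system of the same type whose defect is at least as large.
\end{lemma}

\begin{proof}
We may assume that $N$ is a $\mathrm{II}_1$ factor. Repeated use of Lemma \ref{lem:minors}(a) gives $A(Y)$-independent projections $e'_0\leq\dots\leq e'_D$ with $e'_j\leq e_j$ and $\tau(e'_j)=r_j$. By Lemma \ref{lem:minors}(b), the projection $f:=\ini(e'_DA(Y))$ has trace $r_D$, and $e'_DA(Y)f$ has rank $r_D$. Choose $v\in N$ with $vv^\ast=f$ and $v^\ast v=e'_D$. Then $e'_DAv$ and the $e'_j$ form a system over $e'_DNe'_D$ with the same ranks $r_j$, and the rank at $X$ has not increased. So we may assume that $r_D=\tau(1)$.

Now $a:=e_0A$ is constant and has rank $\tau(e_0)$. Choose $v\in N$ with $vv^\ast=\rs(a)^\perp$ and $v^\ast v=e_0^\perp$. Then $Av$ has its coefficients in $e_0^\perp Ne_0^\perp$. The kernel projections of $A(X)$ and $A(Y)$ lie under $vv^\ast$. Hence the kernels of $Av$ in this corner, at $X$ and at $Y$, have the same traces as those of $A$. With the projections $e_j-e_0$, we obtain the desired regular system.
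\end{proof}

We write $|b|:=\sum_j|b_j|$ for $b\in\R^D$.

\begin{proposition}\label{prop:equilibrium}
There is $m\in[0,\infty)^D$ with $|m|\leq2$ and with the following properties.
\begin{itemize}
\item[(a)] Every system satisfies
\begin{equation}\label{eq:bound}
\df(A)\leq\sum_{j=1}^Dm_j\,(r_D-r_{j-1}).
\end{equation}
This also holds if the coefficients of $A$ are only assumed to lie in $L^0(N)$.
\item[(b)] For every $\eta>0$, there is a regular system with $|b-m|\leq\eta$ and
\begin{equation}\label{eq:tight}
\df(A)\geq\sum_{j=1}^Dm_j\,(r_D-r_{j-1})-\eta.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Let $C\subseteq\R^D\times\R$ be the closure of the set of pairs $(b,\df(A))$ that come from regular systems. Since we can rescale traces and form direct sums, $C$ is a closed convex cone. Every $(b,\kappa)\in C$ satisfies $b_j\geq0$ and $0\leq\kappa\leq|b|$. Hence $C_3:=\{(b,\kappa)\in C\mid|b|\leq3\}$ is compact and convex.

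Define $L:\R^D\to\R^D$ by $(Lb)_j:=b_1+\dots+b_j$, and put $\Psi(b,\kappa):=(Lb,-1)$. As in \cite{HS66}, we apply Brouwer's theorem to the map that sends $x\in C_3$ to the point of $C_3$ nearest to $x-\Psi(x)$. A fixed point $x=(m,\kappa_\ast)$ satisfies
$$\langle\Psi(x),y-x\rangle\geq0\qquad\text{for all }y\in C_3.$$
Taking $y=0$, we find
$$\tfrac12|m|^2\leq\langle Lm,m\rangle\leq\kappa_\ast\leq|m|,$$
so $|m|\leq2$. For any $(b,\kappa)\in C$, we may therefore take $y=x+t(b,\kappa)$ with small $t>0$. This gives $\kappa\leq\langle Lm,b\rangle$. In particular, $\kappa_\ast=\langle Lm,m\rangle$.

For a system of type $b$, the right hand side of \eqref{eq:bound} equals $\langle Lm,b\rangle$. So (b) follows from $x\in C$, and \eqref{eq:bound} follows from Lemma \ref{lem:regular}. If the coefficients $A_w$ are unbounded, multiply $A$ from the right by $(1+\sum_wA_w^\ast A_w)^{-1/2}$. This makes them bounded and changes no rank.
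\end{proof}

\subsection{Reduction of the degree}\label{subsec:reduction}

We come to the central estimate. The idea is that differentiating a nearly extremal system lowers the right hand side of \eqref{eq:bound} by about $\sum_jm_j^2$, while it lowers the defect by at most about $n-\Delta_1(X)$.

\begin{proposition}\label{prop:energy}
The vector $m$ of Proposition \ref{prop:equilibrium} satisfies
$$\sum_{j=1}^Dm_j^2\leq n-\Delta_1(X).$$
\end{proposition}

\begin{proof}
We may assume that $m\neq0$. Let $0<\eta<\min\{1,|m|\}$ and take a regular system as in Proposition \ref{prop:equilibrium}(b). Then $0<r_D=\tau(1_N)\leq3$, and we may assume that $N$ is a $\mathrm{II}_1$ factor. We use the notation $p$, $q$, $\cK$ from Section \ref{sec:linear}, and put
$$\kappa:=\df(A)=\tau(p)=\tau(q),\qquad K_j:=m_1+\dots+m_j,\qquad f_j:=\ini(e_jA(Y)).$$
Note that $r_j\leq K_j+\eta$. By Lemma \ref{lem:minors}(b), we have $\tau(f_j)=r_j$, and $0=f_0\leq f_1\leq\dots\leq f_D=1$.

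(i) We claim that, for $1\leq j\leq D$ and every projection $g\in N$,
\begin{equation}\label{eq:stability}
g\wedge f_{j-1}=0\quad\Longrightarrow\quad\rk(gp)\geq K_j\,\tau(g)-\eta.
\end{equation}
Consider the system given by $Ag^\perp$ and the projections $e_i$, and denote its ranks by $\tilde r_i$. We have $\tilde r_i\geq r_i-\tau(g)$ for all $i$, with equality for $i=D$. For $i<j$, Lemma \ref{lem:minors}(b) gives $\tilde r_i=r_i$. Thus
$$\tilde r_D-\tilde r_{i-1}\leq\begin{cases}r_D-r_{i-1}-\tau(g)&\text{if }i\leq j,\\ r_D-r_{i-1}&\text{if }i>j.\end{cases}$$
By \eqref{eq:rank}, the defect of this system is $\tau(p\wedge g^\perp)=\kappa-\rk(gp)$. Applying \eqref{eq:bound} to it, and then \eqref{eq:tight}, we obtain
$$\kappa-\rk(gp)\leq\sum_{i=1}^Dm_i(r_D-r_{i-1})-K_j\tau(g)\leq\kappa+\eta-K_j\tau(g).$$
This proves \eqref{eq:stability}.

(ii) Put $s:=\min\{1,r_D\}$, and choose projections $e\in M^\op$ and $f\in N$, both of trace $s$. The space $\cS:=(e\otimes1)\cK(1\otimes f)$ is a closed subspace of $\cK$. By Lemma \ref{lem:max-rank}(a), there is $z\in\cS$ such that $f_jz$ has maximal rank in $f_j\cS$ for every $j$. We claim that
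\begin{equation}\label{eq:large-rank}
\rk(z)\geq s\,\big(r_D-2D\sqrt\eta\,\big).
\end{equation}
Put
$$c_j:=e\otimes f_j-\ls(f_jz)=(e\otimes f_j)\wedge\ls(z)^\perp,\qquad\nu_j:=\tau(c_j)=sr_j-\rk(f_jz).$$
Then $c_0=0$ and $c_{j-1}=c_j\wedge f_{j-1}$. Fix $j\geq1$, let $g$ be the projection that Proposition \ref{prop:rectangle} provides for $f_jz$, and put $g':=g-g\wedge f_{j-1}$. Since $c_j\leq e\otimes g$, formula \eqref{eq:rank} gives
$$0\leq\nu_j-\nu_{j-1}=\rk(c_jf_{j-1}^\perp)\leq s\,\rk(gf_{j-1}^\perp)=s\,\tau(g').$$
On the other hand, $g'\leq g$ and $g'\wedge f_{j-1}=0$. So \eqref{eq:stability} and Proposition \ref{prop:rectangle} yield
$$K_j\tau(g')-\eta\leq\rk(g'p)\leq\Big(r_j-\frac{\nu_j}{s}\Big)\tau(g').$$
As $r_j\leq K_j+\eta$ and $\tau(g')\leq3$, it follows that $\nu_j\tau(g')\leq4s\eta$. Hence
$$(\nu_j-\nu_{j-1})^2\leq\nu_j\,s\,\tau(g')\leq4s^2\eta.$$
Summing the square roots over $j$ gives $\nu_D\leq2Ds\sqrt\eta$, which is \eqref{eq:large-rank}.

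(iii) Consider the row $A^z$ from \eqref{eq:derivative}. Filling it up with zero rows, we regard it as a polynomial with coefficients affiliated with $M_n(M^\op\vt N)$. Together with
$$e'_j:=e_{j+1}\quad(0\leq j<D),\qquad e'_D:=1,$$
it forms a system. Indeed, $e_{j+1}A_w=0$ whenever $w$ has degree greater than $j+1$, so $e_{j+1}A^z$ has degree at most $j$. We estimate the defect of this system in two ways, using that $A^z=eA^z$.

For the upper bound, note that its ranks $r'_j$ satisfy
$$r'_D-r'_{j-1}\leq\rk\big(e_j^\perp A^z(Y)\big)\leq\tau(e\otimes e_j^\perp)=s\,(r_D-r_j).$$
So \eqref{eq:bound} gives
\begin{equation}\label{eq:upper}
\df(A^z)\leq s\sum_{j=1}^Dm_j\,(r_D-r_j).
\end{equation}
For the lower bound, we evaluate Proposition \ref{prop:cycles}(a) at $Y$. Since $A(Y)$ is invertible in $L^0(Q\vt N)$, we obtain
$$\rk A^z(Y)\geq\rk\big(A(Y)z\big)=\rk(z)\geq s\,\big(r_D-2D\sqrt\eta\,\big).$$
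At $X$, Proposition \ref{prop:cycles}(b) gives
\begin{align*}
\rk A^z(X)&\leq\rk\big(qA^z(X)\big)+\rk\big(q^\perp eA^z(X)\big)\\
&\leq s\,\big(n-\Delta_1(X)\big)+s\,(r_D-\kappa).
\end{align*}
Consequently,
\begin{equation}\label{eq:lower}
\df(A^z)\geq s\,\Big(\kappa-\big(n-\Delta_1(X)\big)-2D\sqrt\eta\Big).
\end{equation}

(iv) We compare \eqref{eq:upper} with \eqref{eq:lower}, divide by $s$, and insert the lower bound \eqref{eq:tight} for $\kappa$. The result is
$$\sum_{j=1}^Dm_jb_j=\sum_{j=1}^Dm_j(r_j-r_{j-1})\leq n-\Delta_1(X)+\eta+2D\sqrt\eta.$$
Since $|b-m|\leq\eta$, the assertion follows on letting $\eta\searrow0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:proof}

It remains to remove the dependence on $Y$ and $D$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $\Omega$ of non-negative sequences with $\sum_jm_j^2\leq n-\Delta_1(X)$ is weakly compact in $\ell^2$, and each condition \eqref{eq:main} defines a closed subset of it. We show that finitely many of these conditions can be satisfied simultaneously.

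Let finitely many matrices be given, and let $D\geq1$ be at least as large as all values of $d$ that occur. Adding zero rows or columns, we may assume that the matrices are square. We apply \eqref{eq:inner-rank} to their direct sum. This gives $k$ and $y\in M_k(\C)^n$ such that $\operatorname{rank}A(y)=k\rho(A)$ for each of the given matrices $A$. Construct $\Lambda$ with this $k$. Evaluation at $(1,1)\in\T^2$ maps $\Lambda$ onto $M_k(\C)$, so there is $Y\in\Lambda^n$ with $Y(1,1)=y$. A minor of $A(Y)$ which is non-zero at $(1,1)$ is a non-zero trigonometric polynomial, and is thus non-zero almost everywhere. Hence $\rk A(Y)\geq\rho(A)$. The reverse inequality holds for every evaluation, so $\rk A(Y)=\rho(A)$.

Let $m$ be the vector that Proposition \ref{prop:equilibrium} gives for $D$ and $Y$, extended by zeros. By Proposition \ref{prop:energy}, it lies in $\Omega$. A square matrix $A$ of degree at most $d$ is a system over a matrix algebra, with $e_j=0$ for $j<d$ and $e_j=1$ for $j\geq d$. For the given matrices, \eqref{eq:bound} therefore reads
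$$\rho(A)-\rk A(X)\leq(m_1+\dots+m_d)\,\rho(A),$$
which is \eqref{eq:main}.

By compactness, some $m\in\Omega$ satisfies all conditions \eqref{eq:main}. Passing to its non-increasing rearrangement can only increase the partial sums. Finally, \eqref{eq:main-sqrt} follows from the Cauchy--Schwarz inequality, and the statement about $\hat\delta^\star$ and $\delta^\ast$ follows from \eqref{eq:chain}.
\end{proof}

Applying \eqref{eq:main-sqrt} to a single polynomial answers the questions from the introduction. For $\delta^\ast(X)=n$, part (b) is the main theorem of \cite{MSW17}.

\begin{corollary}\label{cor:zero-divisors}
Let $X$ be self-adjoint and let $P\in\cP$ have degree $d\geq1$.
\begin{itemize}
\item[(a)] If $P(X)=0$, then $\delta^\ast(X)\leq\Delta_1(X)\leq n-\frac1d$.
\item[(b)] If $w\in M$ satisfies $P(X)w=0$, then $\rk(w)\leq\sqrt{d\,(n-\delta^\ast(X))}$.
\end{itemize}
\end{corollary}

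None of these estimates can be improved.

\begin{example}
Let $m_1\geq m_2\geq\dots\geq0$ satisfy $\sum_jm_j\leq1$. Let $X_1$ be self-adjoint with mass $m_j$ at $1/j$ and no other atoms, and let $X_2,\dots,X_n$ be standard semicircular elements such that $X_1,\dots,X_n$ are free. Since $\chi^\ast$ is additive for free variables \cite[Section 7]{Voi98}, formula \eqref{eq:one-variable} gives
$$n-\delta^\ast(X)=\sum_jm_j^2.$$
For $P_d:=\prod_{j\leq d}(Z_1-1/j)$, we have $\rk P_d(X)=1-m_1-\dots-m_d$. So \eqref{eq:main} is attained for all $d$ simultaneously.

Given $d$ and $\epsilon\in[0,1/d]$, choose in particular $m_1=\dots=m_d=\sqrt{\epsilon/d}$ and $m_j=0$ for $j>d$. Then $\delta^\ast(X)=n-\epsilon$, and the kernel of $P_d(X)$ has dimension $\sqrt{d\epsilon}$. By Theorem \ref{thm:main} and \eqref{eq:chain}, also $\Delta_1(X)=n-\epsilon$. Thus equality holds in \eqref{eq:main-sqrt}, in Corollary \ref{cor:atoms}, and in Corollary \ref{cor:zero-divisors}(b). For $\epsilon=1/d$ we have $P_d(X)=0$, so Corollary \ref{cor:zero-divisors}(a) is sharp as well. For $d=1$, the example also shows that Theorem \ref{thm:linear} is sharp.
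\end{example}

\begin{remark}
The inequality $\Delta_1\leq\Delta$ can be strict \cite{AMST26}. We do not know whether \eqref{eq:main-sqrt} remains true with $\Delta$ in place of $\Delta_1$ when $d\geq2$. Our proof does not give this, because the coefficients of $A^z$ involve $M^\op$, so that the cycles of the next step need not have finite rank.
\end{remark}

\appendix

\section{Free Fisher information and trace class cycles}

The inequality $\delta^\ast\leq\Delta$ was proved in \cite{CS05}, and its refinement $\delta^\ast\leq\Delta_1$ is due to Charlesworth and Shlyakhtenko; see \cite[Section 1]{AMST26}. For completeness, we give a proof of the version used in \eqref{eq:chain}. It follows the approach of \cite{CS05}.

\begin{proposition}
If $X$ is self-adjoint, then $\hat\delta^\star(X)\leq\Delta_1(X)$.
\end{proposition}

\begin{proof}
Let $\E_t$ be the trace-preserving conditional expectation onto $\vN(X^t)$. By \cite[Corollary 3.9]{Voi98}, we have $t\Phi^\ast(X^t)=\sum_j\|\E_t(S_j)\|_2^2$. Approximation by polynomials shows that $\E_t(a)\to a$ in $L^2$ as $t\searrow0$, for every $a\in L^2(M_0)$. By freeness, sending $a\otimes b^\op$ in the $i$-th component to $aS_ib$ defines an isometry $\iota$ on $L^2(M_0\vt M_0^\op)^n$.

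Fix $j$ and put $\vartheta_t:=S_j-\E_t(S_j)$. This element has norm at most $4$ and is orthogonal to $\vN(X^t)$. Consider the bounded bilinear form
$$B_t(a,b):=t^{-1/2}\,\tau\big(\vartheta_t\,\E_t(a)\,b\big)$$
on $L^2(M_0)$. From $X_i=X_i^t-\sqrt t\,S_i$ and $\tau(\vartheta_t\E_t(aS_i)\E_t(b))=0$, we obtain
$$B_t(aX_i,b)-B_t(a,X_ib)=\tau\big(\vartheta_t\E_t(a)S_ib\big)-\tau\big(\vartheta_t\E_t(aS_i)(b-\E_t(b))\big).$$
This differs from $\tau(\vartheta_taS_ib)$ by at most
$$8\|a-\E_t(a)\|_2\|b\|_2+8\|a\|_2\|b-\E_t(b)\|_2.$$

Now let $T$ be a trace class cycle, and write $T_i=\sum_ka_{ik}\otimes b_{ik}^\op$ with $\sum_k\|a_{ik}\|_2\|b_{ik}\|_2<\infty$. Since $B_t$ defines a continuous functional on the trace class operators, the cycle condition gives
$$\sum_{i,k}\big(B_t(a_{ik}X_i,b_{ik})-B_t(a_{ik},X_ib_{ik})\big)=0.$$
By dominated convergence, $\tau(\vartheta_t\,\iota(T))\to0$ as $t\searrow0$. This extends to all $T$ in the closure of the trace class cycles.

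Let $T$ be the $j$-th row of $E_1$ and put $\sigma_j:=\iota(T)$. Then $\sigma_j$ is the orthogonal projection of $S_j$ onto the image of that closure, and so
$$\|\sigma_j\|_2^2=\tau(S_j\sigma_j)=\lim_{t\searrow0}\tau\big(\E_t(S_j)\sigma_j\big)\leq\|\sigma_j\|_2\,\liminf_{t\searrow0}\|\E_t(S_j)\|_2.$$
We conclude that
$$n-\Delta_1(X)=\tau(E_1)=\sum_{j=1}^n\|\sigma_j\|_2^2\leq\liminf_{t\searrow0}t\,\Phi^\ast(X^t)=n-\hat\delta^\star(X).\qedhere$$
\end{proof}

\end{document}
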